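\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\T{\mathbb{T}}
\newcommand\G{\mathcal{G}}
\newcommand\LL{\mathcal{L}}
\DeclareMathOperator{\lev}{lev}

\begin{document}
\title{The prime pair conjecture for nearly all shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that for every $\eps>0$ there is an even integer $a$ with the following property: for all but a proportion $\eps$ of the integers $h$ coprime to $a$, there are infinitely many primes $p$ such that $ap+h$ is also prime. The proportion may be measured in any sufficiently long interval. Earlier unconditional results of this kind gave a fixed positive proportion of the shifts, and for $a=1$ the parity problem is expected to stop sieve methods at one third.
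\end{abstract}

\maketitle

\section{Introduction}

\subsection{Prime pairs and Siegel zeroes}

For a natural number $a$ and a non-zero integer $h$, let $\pi_{a,h}(x)$ denote the number of primes $p\leq x$ for which $ap+h$ is prime. We call the pair $(a,h)$ \emph{admissible} if $a$ and $h$ are coprime and $ah$ is even. For all other pairs $\pi_{a,h}$ is bounded. The converse was predicted by Dickson~\cite{dickson}, and in quantitative form by Hardy and Littlewood~\cite{hl}.

\begin{conjecture}[Prime pair conjecture]\label{conj}
If $(a,h)$ is admissible, then $ap+h$ is prime for infinitely many primes $p$. In fact $\pi_{a,h}(x)\sim \mathfrak{S}(a,h)x/\log^2x$ for some constant $\mathfrak{S}(a,h)>0$.
\end{conjecture}

The pairs $(1,2)$ and $(2,1)$ correspond to twin primes and Sophie Germain primes. Even the first assertion is not known for any explicit pair.

Heath-Brown~\cite{hb} showed that a Siegel zero of high quality forces the conjectured asymptotic in a range of $x$. For $a=1$, Tao and Ter\"av\"ainen~\cite{tt} widened that range and allowed any number of Liouville factors in addition to the two primes. This route appears now to be closed, since OpenAI~\cite{oa-siegel} has given a proof that Siegel zeroes do not exist (see also~\cite{banks}, \cite{kerr}). One is left with the question of how much of the conclusion can be recovered unconditionally. For two-point correlations with at least one Liouville or M\"obius factor, cancellation has been obtained in the recent preprints~\cite{oa-chowla}, \cite{lww}, \cite{lichtman}, \cite{hughes}. For two primes much less is known, and the following results are representative.

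\begin{theorem}[Prior results on prime pairs]\label{prior}\
\begin{itemize}
\item[(i)] \cite{zhang}, \cite{maynard}, \cite{polymath} There is an $h$ with $0<h\leq 246$ for which $\pi_{1,h}$ is unbounded.
\item[(ii)] \cite{pintz}, \cite{gkkl} The set of natural numbers $h$ for which $\pi_{1,h}$ is unbounded has positive lower density; in fact this density is at least $1/354$.
\item[(iii)] \cite[Corollary 13]{hughes} For each $\kappa>0$ there are infinitely many primes $p'$ such that $p'+2=ap$ with $p$ prime and $a\leq\exp((\log p')^\kappa)$.
\end{itemize}
\end{theorem}

See also~\cite{tuples}, where the sieve of Merikoski~\cite{merikoski} is applied to the problem in (ii). In (iii) the multiplier $a$ grows with $p'$, so that nothing follows about any fixed pair. We know of no earlier result that gives, for any fixed multiplier, as many as half of the admissible shifts. Our main theorem brings the proportion arbitrarily close to one. We write
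$$ d^*(X)\coloneqq\lim_{H\to\infty}\ \sup_{y\in\Z}\frac{|X\cap(y,y+H]|}{H}$$
for the upper Banach density of a set $X\subset\Z$.

\begin{theorem}[Prime pairs for nearly all shifts]\label{main}
There is an absolute constant $A$ with the following property. Let $\eps>0$, and let $w$ be an integer that is sufficiently large depending on $\eps$. Then there are a natural number $a$, whose prime factors are exactly the primes $p\leq w$, and a set $\mathcal{E}\subset\Z$ with
$$ d^*(\mathcal{E})\leq\eps\,\frac{\varphi(a)}{a},$$
such that every integer $h\notin\mathcal{E}$ coprime to $a$ satisfies
\begin{equation}\label{limsup}
\limsup_{x\to\infty}\frac{\pi_{a,h}(x)}{x/\log^Ax}=\infty.
\end{equation}
In particular, for each such $h$ there are infinitely many primes $p$ with $ap+h$ prime.
\end{theorem}

Since $a$ is even, the admissible shifts are precisely the integers coprime to $a$, and these have density $\varphi(a)/a$. Taking $\eps<1/k$ gives the following.

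\begin{corollary}[Runs of shifts]
For every $k$ there are an even integer $a$ and $k$ consecutive admissible shifts $h_1<\dots<h_k$ such that all of $\pi_{a,h_1},\dots,\pi_{a,h_k}$ are unbounded.
\end{corollary}

\begin{remark}
Theorem~\ref{main} falls well short of Conjecture~\ref{conj}, and of the conclusion that~\cite{tt} draws from a Siegel zero. It names no particular $a$ or $h$, the proof gives no bound for $a$, and~\eqref{limsup} is much weaker than an asymptotic. We also prove nothing about three or more forms.
\end{remark}

\begin{remark}
The parity problem, in the heuristic form discussed in~\cite{polymath}, explains why the multiplier is left unspecified. For $a=1$, the usual sieve inputs are consistent with the relation $\lambda(n)\lambda(n+h)=(\frac n3)(\frac{n+h}3)$ holding whenever $n$ and $n+h$ are free of small prime factors, where $\lambda$ is the Liouville function. Only multiples of $3$, and so only one third of the even shifts, could then occur. For a prescribed $a\geq2$, these inputs are consistent with $\lambda(n)\lambda(an+h)=-1$ for every $h$. The proof shows in effect that obstructions of this type cannot be present for all multipliers at once. This remark is not used below.
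\end{remark}

\subsection{Overview of proof}

Call a pair $(a,h)$ \emph{deficient} if~\eqref{limsup} fails. Two linear forms $L(n)=qn+b$ and $L'(n)=aqn+b'$ satisfy
\begin{equation}\label{link}
L'=aL+(b'-ab),
\end{equation}
so they are rarely both prime when $(a,b'-ab)$ is deficient. Assuming that the theorem is false, we build a bounded family of forms with so many links of this kind that it contradicts the multidimensional Selberg sieve.

There are two difficulties. First, a deficient shift prescribes $b'$ modulo $a$, and the requirements coming from different multipliers need not be compatible. We therefore use each form in the role of $L'$ for only one multiplier. The forms then sit on the arcs of a directed graph, with links between consecutive arcs. In any directed graph one can select a quarter of the arcs with no two consecutive, so the sieve must beat the proportion $1/4$. Second, the deficient shifts may be confined to a Bohr set, and the resulting conditions may be inconsistent around a cycle. Here we use the fact that the Bohr set depends on the ratio $a$ but not on $q$.

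The argument has five steps, which occupy Sections~\ref{sec:sieve}--\ref{sec:forms}.
\begin{itemize}
\item[(i)] Show that each of many large clusters of linear forms can be made to contain a prime with probability strictly greater than $1/4$.
\item[(ii)] Construct a directed graph for which $1/4$ is essentially optimal, and in which the out-neighbours of each node lie in separate parts of the graph.
\item[(iii)] Attach to each node a Bohr set of bounded complexity that controls the deficient shifts on its outgoing arcs.
\item[(iv)] Choose the multipliers to be highly divisible, which removes the frequencies of smooth order, and otherwise random, which makes the remaining frequencies independent.
\item[(v)] Use Kronecker's theorem to align the Bohr sets, and select the forms.
\end{itemize}

Step (i) adapts known arguments to forms with distinct leading coefficients. The weights are those of Maynard~\cite{maynard} and Tao, in the smoothed form of~\cite{polymath}. The second moment argument for clusters is due to Banks, Freiberg and Maynard~\cite{bfm}, and the use of Chen's method~\cite{chen} to push its constant below $4$ is due to Merikoski~\cite{merikoski}. We include a proof, which needs no numerical computation because any constant below $4$ suffices. The graph in step (ii) is a version of Zykov's construction~\cite{zykov}. Step (iii) rests on a variant of F{\o}lner's theorem on difference sets~\cite{folner}, proved with the pigeonhole argument of the arithmetic regularity lemma~\cite{green}. None of the preprints from 2026 cited above is used in the proof.

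\section{Notation}\label{sec:notation}

\subsection{General conventions}

The letter $p$ denotes a prime, and $\tau$ is the divisor function. We write $X\ll Y$ or $X=O(Y)$ when $|X|$ is at most a constant times $Y$, and $X\asymp Y$ when $X\ll Y\ll X$. Let $\T\coloneqq\R/\Z$, let $\|\beta\|_\T$ be the distance from $\beta$ to $0$ in $\T$, and put $e(\beta)\coloneqq e^{2\pi i\beta}$ and $\log_xy\coloneqq\log y/\log x$.

A \emph{form} is a polynomial $qn+b$ with $q\in\N$ and $b\in\Z$. A finite family of forms is \emph{admissible} if no two are proportional and their product has no fixed prime divisor.

The density $d^*$ is subadditive, and $d^*(r+aX)=d^*(X)/a$. Every translation invariant mean $\mu$ on $\Z$ satisfies $\mu(X)\leq d^*(X)$, and for any given $X$ there is such a mean with equality.

\subsection{Smooth numbers and Bohr sets}

Given an integer $w\geq2$, put $W\coloneqq\prod_{p\leq w}p$, and call a natural number \emph{smooth} if it divides a power of $W$. Let $\T_0$ be the countable subgroup of $\T$ consisting of the elements of smooth order. Thus
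\begin{equation}\label{cancel}
a\beta\in\T_0\iff\beta\in\T_0\qquad\text{whenever $a$ is smooth.}
\end{equation}
A set $X\subset\Z$ is \emph{$\theta$-large} if $d^*(\{y:r+ay\in X\})\geq\theta$ for some smooth $a$ and some integer $r$.

A \emph{Bohr datum} is a triple $(\Gamma,M,Q)$ in which $M\in\N$, $\Gamma$ is a subset of $\T$ with $|\Gamma|\leq M$, and $Q$ is a positive power of $W$. Its \emph{Bohr set} is
$$ U(\Gamma,M,Q)\coloneqq\{s\in Q\Z:\ \|s\beta\|_\T\leq1/M\text{ for all }\beta\in\Gamma\}.$$
It will be essential to bound $M$ independently of $w$. No bound on $Q$ is needed.

\section{Tools}

\subsection{Combinatorial sieves}

Let $P(z)\coloneqq\prod_{p<z}p$. We quote the linear sieve~\cite[Chapters 11 and 12]{fi} and an upper bound sieve of bounded dimension~\cite[Lemma 6.3]{ik}.

\begin{lemma}[Sieve weights]\label{sieve}\
\begin{itemize}
\item[(i)] Let $D=z^s$ with $2\leq s\leq4$. There are weights $\lambda^\pm_d\in[-1,1]$, depending only on $D,z$ and supported on divisors $d\leq D$ of $P(z)$, such that
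$$\sum_{d|n}\lambda_d^-\leq1_{(n,P(z))=1}\leq\sum_{d|n}\lambda_d^+$$
for all $n$. For every multiplicative $g$ with $0\leq g(p)\leq\min(\frac12,\frac1p+p^{-3/2})$, one has
\begin{align*}
\sum_d\lambda_d^+g(d)&\leq(F_+(s)+o(1))\prod_{p<z}(1-g(p)),\\
\sum_d\lambda_d^-g(d)&\geq(F_-(s)-o(1))\prod_{p<z}(1-g(p))
\end{align*}
as $z\to\infty$, uniformly in $g$ and $s$. Here $F_\pm$ are the functions of the linear sieve. With $\gamma$ denoting Euler's constant, they satisfy
\begin{align*}
sF_-(s)&=2e^\gamma\log(s-1)&&(2\leq s\leq4),\\
sF_+(s)&=2e^\gamma\Big(1+\int_2^{s-1}\frac{\log(y-1)}y\,dy\Big)&&(3\leq s\leq4).
\end{align*}
\item[(ii)] There are weights $\lambda_d\in[-1,1]$, depending only on $z$ and supported on divisors $d\leq z$ of $P(z)$, such that $1_{(n,P(z))=1}\leq\sum_{d|n}\lambda_d$ for all $n$, and
$$\sum_d\lambda_dg(d)\ll\prod_{p<z}(1-g(p))$$
with an absolute constant for every multiplicative $g$ with $0\leq g(p)\leq\min(\frac12,\frac3p)$.
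\end{itemize}
\end{lemma}

\subsection{Kronecker's theorem}

We need a version in which only short relations are tested.

\begin{lemma}\label{kronecker}
For any $d\geq1$ and $M\geq3$ there is a natural number $R$ with the following property. Let $d'\leq d$ and $\beta,\omega\in\T^{d'}$. Suppose that $k\cdot\omega=0$ for every $k\in\{-R,\dots,R\}^{d'}$ with $k\cdot\beta=0$. Then there is an integer $t$ with $\|t\beta_l+\omega_l\|_\T\leq1/M$ for all $l$.
\end{lemma}

\begin{proof}
Choose $R$ so that $\cos^{2R}(\pi/M)<(2R+1)^{-d}$. The function $P(y)\coloneqq\prod_l\cos^{2R}(\pi y_l)$ has non-negative Fourier coefficients supported on $\{-R,\dots,R\}^{d'}$, and $\hat P(0)\geq(2R+1)^{-d}$. By hypothesis, the mean value of $P(t\beta+\omega)$ over $t\in\Z$ is $\sum_{k\cdot\beta=0}\hat P(k)\geq\hat P(0)$. Hence $P(t\beta+\omega)>\cos^{2R}(\pi/M)$ for some $t$, and this $t$ works.
\end{proof}

\subsection{Intersections of translates}

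\begin{lemma}\label{translates}
Let $m,K,M_0\in\N$, let $0<\alpha\leq1$, and let $\theta\colon\N\to(0,1]$ be any function. There is an $M_1$, depending on these quantities but not on $w$, such that the following holds.

Let $B_1,\dots,B_m\subset\Z$ satisfy $d^*(B_i)\geq\alpha$, and let $\Gamma_0\subset\T$ satisfy $|\Gamma_0|\leq M_0$. Then there is a Bohr datum $(\Gamma,M,Q)$ with $\Gamma\supset\Gamma_0$ and $M_0\leq M\leq M_1$, which has this property: for any $\xi\in\Z$ and any $\theta(M)$-large sets $X_1,\dots,X_K\subset\xi+U(\Gamma,M,Q)$, there are distinct $b_l\in X_l$, lying outside any prescribed finite set, such that
$$ d^*\Big(\bigcap_{l=1}^K(B_i+b_l)\Big)\geq\frac12\,d^*(B_i)^K\qquad(1\leq i\leq m).$$
\end{lemma}

\begin{proof}
Put $\eta\coloneqq\alpha^K/(40mK)$. For each $i$ choose an invariant mean $\mu_i$ with $\mu_i(B_i)=d^*(B_i)$, and form the Hilbert space associated with the inner product $\int f\overline g\,d\mu_i$ on $\ell^\infty(\Z)$. The shift $Tf(y)\coloneqq f(y-1)$ acts unitarily on this space. Let $\sigma_i$ be the spectral measure of $1_{B_i}$ on $\T$, and let $\sigma\coloneqq\sum_i\sigma_i$, which has mass at most $m$. List distinct cosets $\beta_1+\T_0,\beta_2+\T_0,\dots$, including all those of positive $\sigma$-measure, in non-increasing order of measure. The $j$-th coset then has measure at most $m/j$.

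Define
$$ j_0\coloneqq M_0+\lceil2\pi/\eta\rceil,\qquad j_{t+1}\coloneqq j_t+\big\lceil8m\eta^{-4}\theta(2j_t)^{-2}\big\rceil.$$
For some $0\leq t\leq m/\eta^2$, the cosets with $j_t<j\leq j_{t+1}$ have total measure at most $\eta^2$. Set $M\coloneqq2j_t$ and $\Gamma\coloneqq\Gamma_0\cup\{\beta_1,\dots,\beta_{j_t}\}$. Then $M$ is bounded as claimed. Choose a positive power $Q$ of $W$ so large that the points $\beta_j+\omega$ with $j\leq j_t$, $\omega\in\T_0$ and $Q\omega\neq0$ have total measure at most $\eta^2$.

Write $1_{B_i}=f_i^\sharp+f_i^\flat$, where $f_i^\sharp$ is the spectral projection to the first $j_{t+1}$ cosets. For $s\in U(\Gamma,M,Q)$ we have $|e(s\beta)-1|\leq2\pi/M\leq\eta$ for all $\beta$ in these cosets outside a set of measure at most $2\eta^2$. Therefore
\begin{equation}\label{sharp}
\|T^sf_i^\sharp-f_i^\sharp\|\leq3\eta.
\end{equation}

Next let $a$ be smooth, let $r\in\Z$, and let $I$ be an interval of integers. Bounding the operator norm of a Gram matrix by its Hilbert--Schmidt norm, we get
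$$\sup_{\|g\|\leq1}\frac1{|I|}\sum_{y\in I}|\langle T^{r+ay}f_i^\flat,g\rangle|^2\leq\Big(\frac1{|I|^2}\sum_{y,y'\in I}|\langle T^{a(y-y')}f_i^\flat,f_i^\flat\rangle|^2\Big)^{1/2}.$$
The average on the right depends on $I$ only through $|I|$. By Wiener's lemma it tends, as $|I|\to\infty$, to the sum of the squared masses that the spectral measure of $f_i^\flat$ gives to the fibres of $\beta\mapsto a\beta$. Each fibre lies in one coset of $\T_0$, so this limit is at most $m/j_{t+1}$. For long $I$ the right-hand side is therefore at most $(2m/j_{t+1})^{1/2}\leq\eta^2\theta(M)/2$.

Since $X_l$ is $\theta(M)$-large, it occupies at least a proportion $\theta(M)/2$ of arbitrarily long progressions $r+aI$, for some fixed $r$ and smooth $a$. Choose $b_l$ uniformly from the part of $X_l$ in such a progression, independently for $l=1,\dots,K$. By~\eqref{sharp}, the last paragraph, and the Cauchy--Schwarz inequality,
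\begin{equation}\label{weak}
\E|\langle T^{b_l-\xi}1_{B_i}-f_i^\sharp,g\rangle|\leq4\eta\qquad\text{for every fixed $g$ with }\|g\|\leq1.
\end{equation}
The function $\phi_i\coloneqq\E\,T^{b_1-\xi}1_{B_i}$ takes values in $[0,1]$ and has mean $\mu_i(B_i)$. By~\eqref{weak} it satisfies $\|\phi_i-f_i^\sharp\|\leq4\eta$. In the product $\prod_lT^{b_l-\xi}1_{B_i}$, replace the factors by $\phi_i$ one at a time. At each replacement the other factors are bounded by $1$ and are independent of the $b_l$ concerned. Hence
$$\E\sum_{i=1}^m\Big|\mu_i\Big(\bigcap_l(B_i+b_l)\Big)-\int\phi_i^K\,d\mu_i\Big|\leq8mK\eta\leq\frac{\alpha^K}4.$$
With probability at least $1/2$ the sum is at most $\alpha^K/2$. If the progressions are long enough, then with probability greater than $1/2$ the $b_l$ are distinct and avoid the prescribed finite set. Since $\int\phi_i^K\,d\mu_i\geq d^*(B_i)^K\geq\alpha^K$, the lemma follows.
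\end{proof}

\section{First step: finding primes in clusters of linear forms}\label{sec:sieve}

\begin{proposition}[Beating one quarter]\label{step-1}
There is an absolute constant $0<c<1/4$ with the following property. For every $N\in\N$ there are $C,A\in\N$ such that, whenever an admissible family of $NC$ forms is split into $N$ clusters of size $C$, there is for each sufficiently large $x$ a random integer $\mathbf n\in(x,2x]$ satisfying:
\begin{itemize}
\item[(i)] for each cluster, the probability that some form in it is prime at $\mathbf n$ is at least $\frac14+2c$;
\item[(ii)] any set of $O(x/\log^Ax)$ integers contains $\mathbf n$ with probability $o(1)$ as $x\to\infty$.
\end{itemize}
\end{proposition}

In this section $0<\delta\leq1/10$ is an absolute constant to be chosen later, $\rho\coloneqq\delta^3$, and $K\coloneqq NC$. The forms are $L_l(n)=q_ln+b_l$ for $1\leq l\leq K$.

\subsection{The weights}

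Let $u_0\coloneqq1/(K\log^{3/2}K)$, and take a smooth function $\psi$ with $1_{[2u_0,K^{-1/2}]}\leq\psi\leq1_{[u_0,2K^{-1/2}]}$. Let $G_0$ be the positive multiple of $\psi(u)/u$ with $\int G_0^2=1$, and put $\kappa\coloneqq(\int G_0)^2$. The normalizing factor is $\asymp u_0^{1/2}$, so for large $K$ we have
\begin{equation}\label{kappa}
K\int uG_0(u)^2\,du\asymp\log^{-1/2}K,\qquad K\kappa\asymp\log^{1/2}K.
\end{equation}
Take a smooth $\chi\colon\R\to[0,1]$ that equals $1$ on $[0,\rho/2]$ and vanishes on $[\rho,\infty)$, and define
$$ G(u)\coloneqq\chi(u_1+\dots+u_K)\prod_{l=1}^KG_0(u_l),\qquad I_j\coloneqq\int\Big(\int G\,du_1\cdots du_j\Big)^2du_{j+1}\cdots du_K$$
for $j=0,1,2$. Clearly $I_j\leq\kappa^j$. For large $K$, the cutoff $\chi$ equals $1$ on the support of $\prod_l G_0(u_l)$ whenever $u_{j+1}+\dots+u_K\leq\rho/4$. Applying Markov's inequality and~\eqref{kappa} to independent variables with density $G_0^2$, we conclude that
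\begin{equation}\label{Ij}
I_j/\kappa^j\to1\qquad\text{as }K\to\infty.
\end{equation}

We now fix $K$ and the forms, and let $x\to\infty$. Put
$$ V\coloneqq\prod_{p\leq\log\log\log x}p,\qquad\LL\coloneqq\frac{\varphi(V)}V\log x.$$
For large $x$, every prime factor of every $q_l$ divides $V$, and the forms have $K$ distinct roots modulo each prime $p\nmid V$. Choose $n_0$ with $(L_l(n_0),V)=1$ for all $l$. Throughout this section $n$ ranges over the integers in $(x,2x]$ congruent to $n_0$ modulo $V$.

Let $\Psi(t)\coloneqq\int_{u_1\geq t_1,\dots,u_K\geq t_K}G(u)\,du$. On $[0,\infty)^K$ this function is smooth, symmetric, and supported where $\sum_lt_l\leq\rho$. For $J\subset\{1,\dots,K\}$ with $|J|\leq2$, define
$$\nu_J(n)\coloneqq\Big(\sum_{\substack{d_l|L_l(n),\ (d_l,V)=1\\ d_l=1\text{ for }l\in J}}\mu(d_1)\cdots\mu(d_K)\Psi(\log_xd_1,\dots,\log_xd_K)\Big)^2,$$
where $\mu$ is the M\"obius function. If $L_l(n)$ is prime for all $l\in J$, then $\nu_\emptyset(n)=\nu_J(n)$. We choose $\mathbf n$ with probability proportional to $\nu_\emptyset(n)$.

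\subsection{A probabilistic model}

Let $\mathbf E_J$ denote expectation in the model in which the residues of $n$ modulo the primes $p\nmid V$ are independent, and each is uniform on the $p-|J|$ classes that are not roots of any $L_l$ with $l\in J$.

Say that $\Phi$ has \emph{level} $y$ if it is a linear combination of indicators of residue classes to squarefree moduli $d\leq y$ coprime to $V$, and the coefficients belonging to each $d$ have total size $O_K(\tau(d)^{O_K(1)})$. For instance, $\nu_J$ has level $x^{2\rho}$. If $\Phi$ has level $x^{9/10}$, then counting integers in progressions gives
\begin{equation}\label{T0}
\sum_n\Phi(n)=\frac xV\,\mathbf E_\emptyset\Phi+O(x^{19/20}).
\end{equation}
If $\Phi$ has level $x^{1/2-\rho}$, then the Bombieri--Vinogradov theorem~\cite[Theorem 17.1]{ik}, with the divisor weights removed by the Cauchy--Schwarz inequality, gives
\begin{equation}\label{T1}
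\sum_{n:\,L_i(n)\text{ prime}}\Phi(n)=(1+o(1))\frac x{V\LL}\,\mathbf E_{\{i\}}\Phi+O\Big(\frac x{\log^{K+2}x}\Big).
\end{equation}
Here we use that a class modulo $d$ on which $L_i$ is coprime to $d$ places $L_i(n)$ in a reduced class modulo $q_iVd$, and that $\varphi(q_iVd)=q_i\varphi(V)\varphi(d)$. The other classes contribute to neither side. Both error terms are $o(x/(V\LL^K))$.

\begin{lemma}\label{model}
For $|J|\leq2$ we have $\mathbf E_J\nu_J=(I_{|J|}+o(1))\LL^{|J|-K}$.
\end{lemma}

\begin{proof}
This is the Euler product calculation of~\cite{polymath}. Let $\Psi_J$ be obtained from $\Psi$ by setting $t_l=0$ for $l\in J$; below, $l$ runs over the indices outside $J$. On the non-negative orthant we may write $\Psi_J(t)=\int f(\xi)\prod_le^{-(1+i\xi_l)t_l}\,d\xi$ with $f$ a Schwartz function. Put $s_l\coloneqq(1+i\xi_l)/\log x$, and define $s'_l$ similarly from $\xi'$. Expanding the square gives
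$$\mathbf E_J\nu_J=\iint f(\xi)f(\xi')\prod_{p\nmid V}\Big(1-\frac1{p-|J|}\sum_l\big(p^{-s_l}+p^{-s'_l}-p^{-s_l-s'_l}\big)\Big)\,d\xi\,d\xi'.$$
The product is $O(\log^{3K}x)$, so we may restrict to $|\xi|,|\xi'|\leq\log^{1/2}x$. Its factor at $p$ equals
$$\big(1+O_K(p^{-2})\big)\prod_l\frac{(1-p^{-1-s_l})(1-p^{-1-s'_l})}{1-p^{-1-s_l-s'_l}}.$$
For $\operatorname{Re}s>0$ and $s\ll\log^{-1/2}x$ we have $\prod_{p\nmid V}(1-p^{-1-s})=(1+o(1))sV/\varphi(V)$. The product over $p$ is therefore
$$(1+o(1))\,\LL^{|J|-K}\prod_l\frac{(1+i\xi_l)(1+i\xi'_l)}{2+i\xi_l+i\xi'_l}.$$
Now remove the restriction on $\xi,\xi'$, and write $(2+i\xi_l+i\xi'_l)^{-1}=\int_0^\infty e^{-(2+i\xi_l+i\xi'_l)t_l}\,dt_l$. The resulting constant is the integral over the orthant of the square of the mixed derivative $(\prod_l\partial_l)\Psi_J$, which is $I_{|J|}$.
\end{proof}

From~\eqref{T0}, \eqref{T1} and Lemma~\ref{model} we obtain
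\begin{equation}\label{first}
\sum_n\nu_\emptyset(n)=(I_0+o(1))\frac x{V\LL^K},\qquad\Prob(L_i(\mathbf n)\text{ prime})=\frac{I_1}{I_0}+o(1).
\end{equation}

\subsection{Pairs of primes}

\begin{lemma}\label{pairs}
For $i\neq j$ and sufficiently large $x$,
$$\Prob(L_i(\mathbf n),L_j(\mathbf n)\text{ both prime})\leq\Big(4-\frac{\delta^2}2+O(\delta^3)\Big)\frac{I_2}{I_0},$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
Put $J\coloneqq\{i,j\}$, $D\coloneqq x^{1/2-3\rho}$, $s\coloneqq3+\delta$ and $z\coloneqq D^{1/s}$, so that $x^\rho<x^{1/10}<z$. Let $t(n)$ be the number of primes in $[z,z^{1+\delta})$ that divide $L_j(n)$. Since $1_{t=0}\leq1-\frac t2+\binom t3$ for all integers $t\geq0$, we have
\begin{equation}\label{chen}
1_{L_j(n)\text{ prime}}\leq\sum_{d|L_j(n)}\lambda_d^+-\frac12\sum_{\substack{z\leq p<z^{1+\delta}\\ p|L_j(n)}}\ \sum_{d|L_j(n)}\lambda_{d,p}^-+1_{(L_j(n),P(z))=1}\binom{t(n)}3.
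\end{equation}
Here $\lambda_d^+$ and $\lambda_{d,p}^-$ are the weights of Lemma~\ref{sieve}(i) for the parameters $(D,z)$ and $(D/p,z)$. We multiply~\eqref{chen} by $\nu_J(n)$ and sum over those $n$ for which $L_i(n)$ is prime.

The first two terms can be evaluated by~\eqref{T1}. In the model $\mathbf E_{\{i\}}$, condition on which primes $p<z$ divide which of the forms outside $J$. This determines $\nu_J\geq0$. After conditioning, the events $p|L_j$ for $p<z$ are independent, with probabilities $g(p)\in\{0,1/(p-K+1)\}$, where we put $g(p)=0$ for $p|V$. Thus Lemma~\ref{sieve}(i) applies to each conditional expectation. Moreover, $\prod_{p<z}(1-g(p))$ is the conditional probability that none of these primes divides $L_j$. As $\nu_J$ depends only on the primes below $z$, we get
$$\mathbf E_{\{i\}}\Big[\nu_J\prod_{p<z}(1-g(p))\Big]=\prod_{p<z,\ p\nmid V}\Big(1-\frac1{p-1}\Big)\mathbf E_J\nu_J=(1+o(1))\frac{e^{-\gamma}s}{\LL\log_xD}\,\mathbf E_J\nu_J.$$
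For $p\geq z$, the event $p|L_j$ has probability $1/(p-1)$ and is independent of the primes below $z$. Using Lemma~\ref{model} and~\eqref{first}, we find that the first two terms contribute to the probability at most $I_2/I_0$ times
\begin{align*}
&\frac{e^{-\gamma}s}{\log_xD}\Big(F_+(s)-\frac12\int_1^{1+\delta}F_-(s-u)\frac{du}u\Big)+o(1)\\
&\qquad=\frac4{1-6\rho}\Big(1+\int_2^{2+\delta}\frac{\log(y-1)}y\Big(1-\frac s{2(s-y)}\Big)dy\Big)+o(1).
\end{align*}
The last integrand is $-(y-2)/4+O(\delta^2)$. As $\rho=\delta^3$, the whole expression is $4-\delta^2/2+O(\delta^3)$.

For the third term of~\eqref{chen}, we majorize the indicator that $L_i(n)$ is prime and $(L_j(n),P(z))=1$ by $\sum_{d|L_i(n)L_j(n)}\lambda_d$, using Lemma~\ref{sieve}(ii) with $x^{1/10}$ in place of $z$. Since $z^{3+3\delta}\leq x^{0.55}$, the resulting summand has level $x^{9/10}$, and~\eqref{T0} applies. In the model $\mathbf E_\emptyset$, the variable $\binom t3$ is independent of the other factors and has mean $O(\delta^3)$. Conditioning as before, now with $g(p)\in\{0,2/(p-K+2)\}$, we bound the sum by
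$$\ll\frac xV\,\delta^3\prod_{p<x^{1/10},\ p\nmid V}\Big(1-\frac2p\Big)\mathbf E_J\nu_J\ll\delta^3I_2\frac x{V\LL^K}$$
for large $x$, with absolute constants. Dividing by the total weight in~\eqref{first} gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{step-1}]
Fix $\delta$ so small that the factor in Lemma~\ref{pairs} is at most $4-\delta^2/4$. Let $Z$ be the number of forms in a given cluster that are prime at $\mathbf n$. By the Cauchy--Schwarz inequality and~\eqref{first},
$$\Prob(Z>0)\geq\frac{(\E Z)^2}{\E Z^2}\geq\frac{(CI_1/I_0)^2}{CI_1/I_0+(4-\delta^2/4)C^2I_2/I_0}-o(1).$$
For fixed $N$ we have $C\kappa\to\infty$ as $C\to\infty$, by~\eqref{kappa}. By~\eqref{Ij}, the last fraction therefore tends to $(4-\delta^2/4)^{-1}$. This gives (i) for large $C$, with $c$ defined by $\frac14+2c=(4-\delta^2/8)^{-1}$.

For (ii), note that $\nu_\emptyset(n)\ll\prod_l\tau(L_l(n))^2$. H\"older's inequality and the standard moment bound for $\tau$ give $\sum_n\nu_\emptyset(n)^2\ll x(\log x)^{16^K}$. The total weight is $\gg x/\log^{K+1}x$. Thus (ii) follows from the Cauchy--Schwarz inequality with $A\coloneqq16^K+2K+4$.
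\end{proof}

\section{Second step: constructing a directed graph}\label{sec:graph}

\begin{proposition}[A graph with no large cut]\label{step-2}
Let $0<c<1/4$. There are $m,\ell\in\N$, a finite directed graph $\G$, and a map $\lev$ from its nodes to $\{1,\dots,\ell\}$ that increases strictly along arcs, such that the following hold.
\begin{itemize}
\item[(i)] Every node $v$ is either a sink or has exactly $m$ out-neighbours $u_1,\dots,u_m$. In the latter case there are disjoint intervals $\mathcal I_1<\dots<\mathcal I_m$ in $\{\lev(v)+1,\dots,\ell\}$ such that $u_i$, and all nodes reachable from $u_i$, have level in $\mathcal I_i$.
\item[(ii)] If an event $E_v$ is given for each node $v$, all in the same finite probability space, then $\Prob(E_u\setminus E_v)<\frac14+c$ for some arc $v\to u$.
\end{itemize}
\end{proposition}

\begin{proof}
Take an integer $m>4/c^2$. Let $\G_0$ be a single node of level $1$. Given $\G_s$, with levels $1,\dots,\ell_s$, form $\G_{s+1}$ as follows. Take $m$ disjoint copies of $\G_s$, and shift the levels of the $i$-th copy by $1+(i-1)\ell_s$. For every choice of one node $u_i$ from each copy, add a new node $v(u_1,\dots,u_m)$ of level $1$, with arcs to $u_1,\dots,u_m$. We take $\G\coloneqq\G_m$. Property (i) is clear.

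Suppose that $\Prob(E_u\setminus E_v)\geq\frac14+c$ for all arcs $v\to u$ of $\G_s$. We show by induction on $s$ that some convex combination $f$ of the indicators $1_{E_u}$ satisfies
\begin{equation}\label{energy}
\E f^2\leq1-sc^2/4.
\end{equation}
For $s=m$ this is absurd, which proves (ii).

The case $s=0$ is trivial. For $\G_{s+1}$, take a convex combination $f_i$ satisfying~\eqref{energy} in the $i$-th copy of $\G_s$. By convexity, $f\coloneqq\frac1m\sum_if_i$ also satisfies~\eqref{energy}. Choose $u_i$ at random from the $i$-th copy according to the coefficients of $f_i$, independently of each other and of the given probability space. Put $v\coloneqq v(u_1,\dots,u_m)$, and let $g$ be the average of $1_{E_v}$ over these choices. At each point of the probability space, $\frac1m\sum_i1_{E_{u_i}}$ has mean $f$ and variance at most $1/m$. Hence
$$\E f(1-g)\geq\E\Big[\frac1m\sum_i1_{E_{u_i}}(1-1_{E_v})\Big]-m^{-1/2}\geq\frac14+\frac c2.$$
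Since $f(1-f)\leq1/4$, we deduce that $\E f(g-f)\leq-c/2$. Consequently
$$\E\Big(f+\frac c2(g-f)\Big)^2\leq\E f^2-\frac{c^2}2+\frac{c^2}4,$$
which closes the induction.
\end{proof}

\section{Third step: attaching Bohr sets to the nodes}\label{sec:bohr}

For the rest of the paper, $c$ is the constant of Proposition~\ref{step-1}, and $\G,m,\ell$ are given by Proposition~\ref{step-2}. Let $N$ be the number of arcs of $\G$, let $C,A$ be the corresponding constants in Proposition~\ref{step-1}, and put $K\coloneqq NC$. All of these are absolute. With this value of $A$, a pair $(a,h)$ is deficient precisely when $\pi_{a,h}(x)=O_{a,h}(x/\log^Ax)$.

Fix $0<\eps<1/2$, and let $w\geq K$ be sufficiently large depending on $\eps$. Suppose for contradiction that the conclusion of Theorem~\ref{main} fails with $2\eps$ in place of $\eps$. Then, for every smooth multiple $a$ of $W$, the set of $h$ coprime to $a$ with $(a,h)$ deficient has upper Banach density greater than $2\eps\varphi(a)/a$.

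For such an $a$, and for $0<r<a$ coprime to $a$, put
$$ B(a,r)\coloneqq\{y\in\Z:\ (a,r+ay)\text{ is deficient}\}.$$
Call $(a,r)$ \emph{heavy} if $d^*(B(a,r))\geq\eps$. By the subadditivity of $d^*$,
\begin{equation}\label{heavy}
\#\{r:(a,r)\text{ is heavy}\}\geq\eps\varphi(a)\qquad\text{for every smooth multiple $a$ of $W$.}
\end{equation}

An arc is \emph{beyond} a node $v$ if it lies on a directed path starting at $v$. An \emph{assignment beyond $v$} gives a heavy pair $(a_{v'u},r_{v'u})$ to each arc $v'\to u$ beyond $v$. It restricts to an assignment beyond each out-neighbour of $v$. Define
$$\alpha(M)\coloneqq\eps(3M)^{-M},\qquad\theta(M)\coloneqq\tfrac12\alpha(M)^K.$$

\begin{proposition}[Bohr sets at the nodes]\label{step-3}
There is a natural number $M_*$ depending only on $\eps$ with the following property. To each node $v$ and each assignment beyond $v$ one can attach a Bohr datum $(\Gamma_v,M_v,Q_v)$ with $M_v\leq M_*$, and a set $B_{vu}\subset B(a_{vu},r_{vu})$ for each arc $v\to u$, such that the following hold with $U_v\coloneqq U(\Gamma_v,M_v,Q_v)$.
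\begin{itemize}
\item[(i)] For each arc $v\to u$ we have $d^*(B_{vu})\geq\alpha(M_u)$, and
$$\|a_{vu}(s+y-y')\beta\|_\T\leq\frac2{3M_u}\qquad(s\in U_v,\ y,y'\in B_{vu},\ \beta\in\Gamma_u).$$
\item[(ii)] For any $\xi\in\Z$ and any $\theta(M_v)$-large sets $X_1,\dots,X_K\subset\xi+U_v$, there are distinct $b_l\in X_l$, lying outside any prescribed finite set, such that
$$ d^*\Big(\bigcap_{l=1}^K(B_{vu}+b_l)\Big)\geq\theta(M_u)\qquad\text{for every arc }v\to u.$$
\end{itemize}
\end{proposition}

\begin{proof}
We use downward induction on the level. For a sink, take the datum $(\emptyset,1,W)$. Then (ii) holds because large sets are infinite.

Now let $v$ be any other node. For an arc $v\to u$, partition $\T^{\Gamma_u}$ into at most $(3M_u)^{M_u}$ cubes of side $1/(3M_u)$. For one of these cubes, the set of $y\in B(a_{vu},r_{vu})$ for which $(a_{vu}y\beta)_{\beta\in\Gamma_u}$ lies in the cube has upper Banach density at least $\alpha(M_u)$. Let $B_{vu}$ be this set. Apply Lemma~\ref{translates} to the $m$ sets $B_{vu}$, with
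$$\Gamma_0\coloneqq\bigcup_{v\to u}a_{vu}\Gamma_u,\qquad M_0\coloneqq3\sum_{v\to u}M_u,\qquad\alpha\coloneqq\min_{v\to u}\alpha(M_u).$$
This yields a datum $(\Gamma_v,M_v,Q_v)$ satisfying (ii). Property (i) follows from $a_{vu}\Gamma_u\subset\Gamma_v$ and $M_v\geq3M_u$. Finally, $M_v$ is bounded in terms of $\eps$ and the $M_u$, and $\G$ is a fixed finite graph. This gives $M_*$.
\end{proof}

Let $R$ be given by Lemma~\ref{kronecker} for $d=mM_*$ and $M=3M_*$. It depends only on $\eps$. Put
$$\Delta_v\coloneqq\Big\{\sum_{\beta\in\Gamma_v}k_\beta\beta:\ k_\beta\in\{-R,\dots,R\}\Big\}.$$
Replacing $Q_v$ by a higher power of $W$ only shrinks $U_v$, and so preserves Proposition~\ref{step-3}. We may therefore assume that
\begin{equation}\label{kill}
Q_v\omega=0\qquad\text{for all }\omega\in\Delta_v\cap\T_0.
\end{equation}
We fix all of these choices once and for all. Thus $\Gamma_v,M_v,Q_v,\Delta_v$ are functions of the assignment beyond $v$ and of nothing else.

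\section{Fourth step: choosing the multipliers}\label{sec:multipliers}

\begin{proposition}[Independent multipliers]\label{step-4}
One can give each node $v$ a smooth multiple $q_v$ of $W$ and an integer $r_v$ coprime to $W$ so that the following hold.
\begin{itemize}
\item[(i)] For each arc $v\to u$, the ratio $a_{vu}\coloneqq q_u/q_v$ is a smooth multiple of $W$. If $r_{vu}$ denotes the least positive residue of $r_u$ modulo $a_{vu}$, then $(a_{vu},r_{vu})$ is heavy.
\item[(ii)] For the resulting assignment, $Q_u$ divides $a_{vu}$ for each arc $v\to u$.
\item[(iii)] If $v$ has out-neighbours $u_1,\dots,u_m$, and $\omega_i\in\Delta_{u_i}$ satisfy $\sum_ia_{vu_i}\omega_i\in\T_0$, then $\omega_i\in\T_0$ for all $i$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $S\in\N$, depending only on $\eps$, such that $H\coloneqq(2S)^\ell$ satisfies $H^2(1-\eps)^S\leq1/4$. The $q_v$ will be selected from a chain
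$$ q(j)\coloneqq\prod_{j'=1}^jW^{t_{j'}}z_{j'}\qquad(1\leq j\leq H),$$
where $t_j\in\N$ and $z_j\in\{1,\dots,w\}$.

We first choose $t_H,t_{H-1},\dots,t_1$, in this order. Suppose that $t_{j+1},\dots,t_H$ have been fixed. As $z_1,\dots,z_H$ vary, the ratios $q(j'')/q(j')$ with $j\leq j'<j''$ take only finitely many values. So there are only finitely many assignments beyond a node $u$ that use only such ratios. Take $t_j$ so large that $W^{t_j}$ is divisible by all of the corresponding moduli $Q_u$, for all nodes $u$.

Next choose $z_1,\dots,z_H$ uniformly from $\{1,\dots,w\}$. Fix a power of $W$ divisible by every possible value of $q(H)$, and choose integers $r(1),\dots,r(S)$ uniformly from a reduced residue system to this modulus. All these choices are independent.

A \emph{scheme} consists of a strictly increasing map $\iota\colon\{1,\dots,\ell\}\to\{1,\dots,H\}$ and an arbitrary map $\varsigma\colon\{1,\dots,\ell\}\to\{1,\dots,S\}$. There are at most $(HS)^\ell$ schemes, and each defines
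$$ q_v\coloneqq q(\iota(\lev v)),\qquad r_v\coloneqq r(\varsigma(\lev v)).$$
Any scheme satisfying (i) also satisfies (ii). Indeed, for an arc $v\to u$ put $j\coloneqq\iota(\lev u)$. Then $W^{t_j}$ divides $a_{vu}$, and $Q_u$ divides $W^{t_j}$ by the choice of $t_j$.

We turn to (i). By~\eqref{heavy} and the union bound, the following holds with probability at least $3/4$: for every pair $j<j'$ there is an $s\leq S$ such that $q(j')/q(j)$ and the corresponding residue of $r(s)$ form a heavy pair. In that case, colour each pair $j<j'$ with such an $s$. In any set of at least $(2S)^k$ indices, with $k\geq1$, the largest index is joined in a single colour to at least $(2S)^{k-1}$ of the others. Applying this $\ell$ times gives indices $\iota(\ell)>\dots>\iota(1)$ such that the colour of a pair of them depends only on its larger member. These indices and colours form a scheme satisfying (i).

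It remains to show that violations of (iii) are unlikely. Fix a scheme, a node $v$ with out-neighbours $u_1,\dots,u_m$ ordered as in Proposition~\ref{step-2}(i), and an index $i\leq m$. Say that there is a \emph{resonance} if all arcs beyond $u_1,\dots,u_i$ carry heavy pairs, and
\begin{equation}\label{resonance}
a_{vu_1}\omega_1+\dots+a_{vu_i}\omega_i\in\T_0
\end{equation}
for some $\omega_1\in\Delta_{u_1},\dots,\omega_i\in\Delta_{u_i}$ with $\omega_i\notin\T_0$.

Put $j\coloneqq\iota(\min\mathcal I_i)$, and condition on all the random choices except $z_j$. An arc beyond $u_{i'}$ has the levels of both its ends in $\mathcal I_{i'}$, so its ratio does not involve $z_j$. The conditioning therefore determines whether $\Delta_{u_1},\dots,\Delta_{u_i}$ are defined, and if so it determines these sets. It also determines $a_{vu_1},\dots,a_{vu_{i-1}}$. On the other hand, $a_{vu_i}$ is a fixed smooth number times $z_j$. The absolute difference of two distinct values of $z_j$ is smooth. Hence, by~\eqref{cancel}, for given $\omega_1,\dots,\omega_i$ at most one value of $z_j$ satisfies~\eqref{resonance}. A resonance thus has probability at most $(2R+1)^{mM_*}/w$.

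Summing over the scheme, $v$ and $i$, the probability that there is any resonance is $O_\eps(1/w)$, which is at most $1/4$ for large $w$. So there is an outcome with no resonance in which some scheme satisfies (i). This scheme also satisfies (iii), since otherwise the largest $i$ with $\omega_i\notin\T_0$ would give a resonance.
\end{proof}

\section{Fifth step: selecting the linear forms}\label{sec:forms}

Fix the numbers given by Proposition~\ref{step-4}, together with the corresponding objects from Proposition~\ref{step-3}. We first align the Bohr sets.

\begin{lemma}[Choice of centres]\label{centres}
There are integers $\xi_v\equiv r_v\pmod{Q_v}$ such that, for every arc $v\to u$,
\begin{equation}\label{nest}
r_{vu}+a_{vu}(\xi_v+U_v+B_{vu})\subset\xi_u+U_u.
\end{equation}
\end{lemma}

\begin{proof}
We use downward induction on the level, taking $\xi_v\coloneqq r_v$ for a sink. Otherwise let $u_1,\dots,u_m$ be the out-neighbours of $v$, and abbreviate $a_i\coloneqq a_{vu_i}$. Pick $y_i\in B_{vu_i}$, and put
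$$ n_i\coloneqq r_{vu_i}+a_i(r_v+y_i)-\xi_{u_i}.$$
By Proposition~\ref{step-4}(ii) we have $n_i\equiv r_{u_i}-\xi_{u_i}\equiv0\pmod{Q_{u_i}}$.

We apply Lemma~\ref{kronecker} to the vectors with entries $Q_va_i\beta$ and $n_i\beta$, indexed by the pairs $(i,\beta)$ with $\beta\in\Gamma_{u_i}$. A relation for the first vector with coefficients in $\{-R,\dots,R\}$ reads $Q_v\sum_ia_i\omega_i=0$ with $\omega_i\in\Delta_{u_i}$. By~\eqref{cancel} and Proposition~\ref{step-4}(iii), all the $\omega_i$ lie in $\T_0$. By~\eqref{kill} we then have $\sum_in_i\omega_i=0$, as the lemma requires. So there is an integer $t$ with
$$\|(n_i+a_iQ_vt)\beta\|_\T\leq\frac1{3M_*}\qquad(1\leq i\leq m,\ \beta\in\Gamma_{u_i}).$$
Set $\xi_v\coloneqq r_v+Q_vt$. For $s\in U_v$ and $y\in B_{vu_i}$ we have
$$ r_{vu_i}+a_i(\xi_v+s+y)-\xi_{u_i}=(n_i+a_iQ_vt)+a_i(s+y-y_i).$$
This integer is divisible by $Q_{u_i}$. By the choice of $t$ and Proposition~\ref{step-3}(i), it lies in $U_{u_i}$.
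\end{proof}

\begin{proposition}[Clusters on the arcs]\label{step-5}
There are pairwise disjoint sets $\mathcal C_{vu}\subset\xi_u+U_u$ of size $C$, one for each arc $v\to u$, with the following property. For any consecutive arcs $v'\to v\to u$, and any $b\in\mathcal C_{v'v}$ and $b'\in\mathcal C_{vu}$, the pair $(a_{vu},b'-a_{vu}b)$ is deficient.
\end{proposition}

\begin{proof}
We treat the nodes in order of increasing level. At the node $v$ we choose the sets $\mathcal C_{v'v}$ on its incoming arcs. For each outgoing arc we also produce a $\theta(M_u)$-large set $X_{vu}\subset\xi_u+U_u$, from which $\mathcal C_{vu}$ will later be chosen.

If $v$ has no incoming arc, put $X_{vu}\coloneqq r_{vu}+a_{vu}(\xi_v+B_{vu})$. This has the required properties by~\eqref{nest} and Proposition~\ref{step-3}(i).

Otherwise the sets $X_{v'v}$ on the incoming arcs have already been produced. List each of them $C$ times, and repeat one of them further so that the list has length $K$. Proposition~\ref{step-3}(ii), with $\xi=\xi_v$, gives distinct integers $b_1,\dots,b_K$, one from each set in the list, none of which has been used before. Take $C$ of these for each $\mathcal C_{v'v}\subset X_{v'v}$, and put
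$$ X_{vu}\coloneqq r_{vu}+a_{vu}\bigcap_{l=1}^K(B_{vu}+b_l).$$
This set is $\theta(M_u)$-large, and it lies in $\xi_u+U_u$ by~\eqref{nest}. For $b'\in X_{vu}$ and any $l$, we have $b'-a_{vu}b_l\in r_{vu}+a_{vu}B_{vu}$. Since $B_{vu}\subset B(a_{vu},r_{vu})$, the pair $(a_{vu},b'-a_{vu}b_l)$ is deficient.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
To each arc $v\to u$ associate the cluster of forms $q_un+b$ with $b\in\mathcal C_{vu}$. Each such $b$ is congruent to $r_u$ modulo $W$, so it is coprime to $W$ and hence to $q_u$. The $K$ forms are thus primitive and distinct, so no two are proportional. They have no roots modulo a prime $p\leq w$, and at most $K<p$ roots in total modulo a prime $p>w$. The family is therefore admissible.

For large $x$, let $\mathbf n$ be the random integer of Proposition~\ref{step-1}. For each node $u$, let $E_u$ be the event that some form on an arc ending at $u$ is prime at $\mathbf n$.

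Fix an arc $v\to u$. With probability at least $\frac14+2c$, some form $L'$ on this arc is prime at $\mathbf n$, and then $E_u$ occurs. If $E_v$ occurs as well, then some form $L$ on an arc $v'\to v$ is also prime at $\mathbf n$. By~\eqref{link} and Proposition~\ref{step-5}, we have $L'=a_{vu}L+h$ with $(a_{vu},h)$ deficient. There are finitely many such pairs $L,L'$, and each pair is simultaneously prime at only $O(x/\log^Ax)$ integers in $(x,2x]$. Proposition~\ref{step-1}(ii) now gives
$$\Prob(E_u\setminus E_v)\geq\frac14+2c-o(1)$$
for every arc $v\to u$. For large $x$ this contradicts Proposition~\ref{step-2}(ii), and the theorem follows.
\end{proof}

\end{document}
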